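\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,algorithm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{itemsep=0em}

\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\cl}[1]{(#1)\text{-}\mathsf{Clique}\text{-}\mathsf{Listing}}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\rest}{rest}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\agr}{agr}

\title{Listing Many Cliques in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

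\begin{document}
\maketitle

\begin{abstract}
We show that the $k$-cliques of an $n$-node graph can be listed in time almost linear in their number $t$, even when $t$ is polynomially smaller than $n^k$. For every constant $k\ge3$ we give a deterministic algorithm and a Las Vegas algorithm that run, respectively, in time
\[
\left(n^{k-\frac{2}{15}\lfloor 2k/5\rfloor}+t\right)n^{o(1)}
\qquad\text{and}\qquad
\tO\left(n^{k-\frac{1}{200}\lfloor 2k/5\rfloor}+t\right).
\]
For example, triangles can be listed in $(n^{2.867}+t)\,n^{o(1)}$ time. The second bound shows that the Clique Listing Hypothesis, which rules out time $O(n^{k-\eps}+t)$, fails as soon as a polylogarithmic factor is allowed.

Both bounds extend to the setting where the input is the list of the $\Delta_\ell$ $\ell$-cliques of the graph, for any $1\le\ell<k$. There, Dalirrooyfard, Mathialagan, Vassilevska Williams and Xu [STOC'24] obtained time $\tO\big(t\cdot(\Delta_\ell^{k/\ell}/t)^{2/(k(k-\ell))}\big)$ for large $t$, assuming that the matrix multiplication exponent is $2$. We obtain time $t^{1+o(1)}$ for all $t\ge\Delta_\ell^{e}$, with an explicit $e<k/\ell$. Neither this bound nor its optimality depends on any hypothesis. For $k\ge21$, our range of $t$ contains all of theirs.

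The main tool is a short algorithm that computes selected entries of many thin matrix products at an amortized cost of $n^{o(1)}$ per entry. It uses rectangular matrix multiplication as a black box.
\end{abstract}

\section{Introduction}

Listing the cliques of a fixed size $k$ is one of the basic problems on graphs. It is a primitive in network analysis and a standard example of a cyclic join in database theory. The case $k=3$ is also the starting point of many reductions in fine-grained complexity.

Write $\Delta_\ell$ for the number of $\ell$-cliques of the input graph, so that $\Delta_1=n$ and $\Delta_2=m$, and write $t=\Delta_k$ for the size of the output. Given the $\ell$-cliques, the $k$-cliques can be listed in $\tO(\Delta_\ell^{k/\ell})$ time.\footnote{The notation $\tO$ suppresses factors that are polylogarithmic in the input size.} This is due to Chiba and Nishizeki~\cite{CN85} for $\ell=2$; see~\cite{DMVX24} for general $\ell$. The bound matches the largest possible value of $t$, and the goal of \textbf{output-sensitive} algorithms is to do better when $t$ is smaller.

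Bj\"orklund, Pagh, Vassilevska Williams and Zwick~\cite{BPVZ14} gave such algorithms for triangles. Dalirrooyfard, Mathialagan, Vassilevska Williams and Xu~\cite{DMVX24} extended them to all $k$ and $\ell$. If the matrix multiplication exponent $\omega$ equals $2$, their main theorem gives the running time
\begin{equation}\label{eq:old}
\tO\left(t\cdot\Big(\Delta_\ell^{k/\ell}\big/t\Big)^{\frac{2}{k(k-\ell)}}\right)
\qquad\text{for } t\ge\Delta_\ell^{\gamma_{k,\ell}},\quad
\gamma_{k,\ell}=\frac{k(k^2-2k-1)}{\ell(k^2-k-\ell-1)}.
\end{equation}
For triangles in $n$-node graphs this is $\tO(nt^{2/3})$. Extending earlier lower bounds for triangles~\cite{Pat10,KPP16,VX20}, they also proved that~\eqref{eq:old} is optimal under the Exact-$k$-Clique hypothesis. This indicated that the cost per clique must be polynomial whenever $t$ is polynomially below its maximum.

That evidence is now gone, since Alman and Vassilevska Williams~\cite{AV26} refuted the Exact-$k$-Clique hypothesis. Their key subroutine computes a given set $W$ of entries of the product of an $N\times D$ matrix and a $D\times N$ matrix. When $D$ is a small power of $N$, it takes $\tO(N^2/D^{\delta}+|W|D^{q})$ time for certain constants $\delta,q>0$ (see also~\cite{KL26,Maj26,CIMY26}). Computing selected entries is the central step in triangle listing. However, the subroutine pays $D^q$ for each entry, so a listing algorithm built directly on it still pays a polynomial amount for each triangle. Bringmann and Gorbachev~\cite{BG26} observe that the result of~\cite{AV26} does not seem to immediately break the following hypothesis, and they use it to prove lower bounds for subgraph listing.

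\begin{hypothesis}[Clique Listing Hypothesis, as stated in~\cite{BG26}]\label{hyp:clh}
For no constants $k\ge3$ and $\eps>0$ can the $t$ $k$-cliques of an $n$-node graph be listed in $O(n^{k-\eps}+t)$ time.
\end{hypothesis}

The one lower bound that is certain to survive is the time $\Omega(t)$ needed to write the output. We ask whether it can be reached.

\begin{question}\label{q1}
Can $k$-cliques be listed in time almost linear in $t$, when $t$ is polynomially smaller than $n^k$?
\end{question}

\begin{question}\label{q2}
Is the same possible in terms of $\Delta_\ell$, for every $\ell<k$?
\end{question}

\subsection{Our Contributions}

We answer both questions affirmatively for every $k\ge3$. None of our results assumes $\omega=2$ or any hardness hypothesis.

\paragraph{Optimal algorithms for listing many $k$-cliques.}
Our main result is the following.

\begin{theorem}\label{thm:main}
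For every constant $k\ge3$, the $t$ $k$-cliques of an $n$-node graph can be listed deterministically in time
\[
\left(n^{k-\frac{2}{15}\lfloor 2k/5\rfloor}+t\right)n^{o(1)}.
\]
\end{theorem}

The algorithm is optimal up to the $n^{o(1)}$ factor whenever the second term dominates. For triangles this means $t\ge n^{43/15}$, and for large $k$ it means roughly $t\ge n^{0.947k}$. The constant $2/15$ uses the rectangular matrix multiplication bounds of Uzna\'nski~\cite{Uzn26}, which build on OpenAI's proof of $\omega\le9/4$~\cite{Ope26}.

\paragraph{Polylogarithmic time per clique.}
With Coppersmith's algorithm from 1982~\cite{Cop82} in place of these bounds, the range of $t$ is smaller but the overhead drops.

\begin{theorem}\label{thm:polylog}
For every constant $k\ge3$, there is a Las Vegas algorithm that lists the $t$ $k$-cliques of an $n$-node graph in expected time
\[
\tO\left(n^{k-\frac{1}{200}\lfloor 2k/5\rfloor}+t\right).
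\]
\end{theorem}

So, for randomized algorithms, Hypothesis~\ref{hyp:clh} can be true only because of a polylogarithmic factor in front of $t$.

\paragraph{Listing from a list of $\ell$-cliques.}
For a constant $0<\sigma<1/2$ and integers $1\le\ell<k$, define $e_{k,\ell}=e_{k,\ell}(\sigma)$ by
\begin{equation}\label{eq:e}
e_{k,1}=k-\sigma\lfloor 2k/5\rfloor,
\qquad
1-\frac1{e_{k,\ell}}=\prod_{j=k-\ell+1}^{k}\left(1-\frac1{e_{j,1}}\right).
\end{equation}
If every $e_{j,1}$ were equal to $j$, the product would telescope to $1-\ell/k$. Since $e_{j,1}\le j$, with strict inequality for $j\ge3$, we have $1<e_{k,\ell}<k/\ell$ for all $k\ge3$. Table~\ref{tab:e} gives some values.

\begin{theorem}\label{thm:kl}
Let $k\ge3$ and $1\le\ell<k$ be constants. Given the $\ell$-cliques of a graph, its $t$ $k$-cliques can be listed
\begin{enumerate}[label=(\alph*)]
\item deterministically in time $\big(\Delta_\ell^{e_{k,\ell}(2/15)}+t\big)\Delta_\ell^{o(1)}$, and
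\item by a Las Vegas algorithm in expected time $\tO\big(\Delta_\ell^{e_{k,\ell}(1/200)}+t\big)$.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c|c}
 & $k=3$ & $k=4$ & $k=5$ & $k=6$\\\hline
$\ell=1$ & 2.867 \ (3) & 3.867 \ (4) & 4.734 \ (5) & 5.734 \ (6)\\
$\ell=2$ & 1.483 \ (3/2) & 1.934 \ (2) & 2.409 \ (5/2) & 2.867 \ (3)\\
$\ell=3$ & -- & 1.319 \ (4/3) & 1.615 \ (5/3) & 1.934 \ (2)
\end{tabular}
\caption{The exponents $e=e_{k,\ell}(2/15)$, rounded up. Listing takes time $t^{1+o(1)}$ for all $t\ge\Delta_\ell^{e}$. In parentheses is $k/\ell$, the only exponent of $t$ at which~\eqref{eq:old} is almost linear.}
\label{tab:e}
\end{table}

For $t=\Theta(\Delta_\ell^{\gamma})$ with $e_{k,\ell}(2/15)\le\gamma<k/\ell$, Theorem~\ref{thm:kl} beats~\eqref{eq:old} by a polynomial factor. Thus the running time that was conditionally optimal in~\cite{DMVX24} is not optimal for any $k\ge3$ and $\ell<k$. For $k\ge21$ we show that $e_{k,\ell}(2/15)<\gamma_{k,\ell}$ for every $\ell$ (Proposition~\ref{prop:range}). For these $k$ we therefore determine the complexity of listing, up to $t^{o(1)}$ factors, in the \emph{entire} range of~\eqref{eq:old}.

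\paragraph{Selected entries of many products.}
All of the above follows from one result about matrices.

\begin{theorem}\label{thm:batch}
Let $D\le N^{2/15}$ and $W\subseteq[N]^2$. Suppose we are given at least $\sqrt N$ pairs of matrices $X\in\mathbb Z^{N\times D}$, $Y\in\mathbb Z^{D\times N}$ with $O(\log N)$-bit entries. Then the entries $(XY)[a,b]$ with $(a,b)\in W$ can be computed for all the pairs, deterministically, in amortized time
\[
\big(|W|+N^{2-2/15}D\big)N^{o(1)}\quad\text{per pair.}
\]
\end{theorem}

Unlike the subroutine of~\cite{AV26}, this has no factor $D^q$. In exchange it needs many products with a common set $W$, which is the situation that arises in listing.

\paragraph{What remains open.}
We fall short of the ideal result in two ways. First, we do not remove the polylogarithmic factor from Theorem~\ref{thm:polylog}, so we do not refute Hypothesis~\ref{hyp:clh} in its literal form. Second, one would like the additive term to be the time needed to \emph{detect} a $k$-clique. For triangles, detection takes at most $n^{9/4+o(1)}$ time, while our additive term is $n^{43/15}$. For small $t$ the algorithms of~\cite{BPVZ14,DMVX24} remain faster than ours.

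\subsection{Our Techniques}

\paragraph{From listing to selected entries.}
Take a tripartite graph on parts $A,B,C$, and let $W$ be the set of edges between $A$ and $B$ that lie in about $\lambda$ triangles. Split $C$ at random into about $\lambda$ buckets. Each bucket defines a thin matrix product, and the entries of these products at the positions in $W$ reveal a constant fraction of the triangles through $W$. This is the approach of~\cite{GKL09,BPVZ14}, on which~\cite{DMVX24} also builds. Only $\lambda|W|=O(t)$ entries are needed. These algorithms compute all $\lambda|A||B|$ entries, and this is where they lose a polynomial factor.

\paragraph{Adding columns together.}
Arrange the products in $M$ groups of $Q$ products each. We distribute the columns of all the products among \emph{cells}, so that each cell receives one column from every group, and we compute only the sum of the columns in each cell. The table of these sums is a single thin product, and it is $M$ times smaller than the table of all entries.

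To recover an entry from its cell we must subtract the $M-1$ unwanted terms. Fix a group and a column index $b$, and consider the $Q$ cells that hold the $b$-th columns of this group. We lay out the cells so that all the other columns in these $Q$ cells come from polynomially fewer than $Q$ different products. The corrections then form another thin product. Its columns are indexed by the $Q$ cells, and its rows by the nodes $a$ with $(a,b)\in W$. Because $b$ is fixed, restricting to $W$ just deletes rows. Every entry of this second product is therefore one that we need.

\paragraph{Origins of the ideas.}
Writing each wanted entry as a shared precomputed part plus a private correction is the strategy of~\cite{AV26}. Adding and subtracting terms so that the pieces can be evaluated in different orders is also central to the hyperclique algorithm of Alman, Li, Pant, Pratt and Williams~\cite{ALPPW26}. Sending one sum to many receivers, each of which cancels the unwanted terms using a small amount of side information, is the idea of coded caching~\cite{MN14}. Such schemes are closely related to Ruzsa--Szemer\'edi graphs~\cite{AMS12,STD17}. Our layout uses a weak design in the sense of Raz, Reingold and Vadhan~\cite{RRV02}, a relaxation of the designs of Nisan and Wigderson~\cite{NW94}. What is new here, to our knowledge, is that with such a layout the cancellation itself becomes a thin matrix product with no wasted entries.

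\paragraph{Larger cliques.}
We pass from triangles to $k$-cliques by the reduction of Ne\v{s}et\v{r}il and Poljak~\cite{NP85}, with parts of unequal size. We pass from $\ell=1$ to general $\ell$ by the light/heavy recursion of~\cite{AYZ97,DMVX24}. Our running times are linear in $t$, so the output costs of the recursive calls simply add up.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and the matrix multiplication bounds that we use. Section~\ref{sec:batch} proves Theorem~\ref{thm:batch}, and Section~\ref{sec:tri} applies it to triangles. Section~\ref{sec:cliques} proves Theorems~\ref{thm:main}, \ref{thm:polylog} and~\ref{thm:kl} and compares our range of $t$ with that of~\eqref{eq:old}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and take logarithms in base $2$. We work on a word RAM with words of logarithmic length. A running time $T\cdot n^{o(1)}$ means that for every $\eps>0$ there is an algorithm with running time $O(Tn^\eps)$. For a matrix $X$, the submatrix with rows $R$ and columns $Z$ is $X[R,Z]$.

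\paragraph{Matrix multiplication.}
Let $\MM(x,y,z)$ be the time to read and multiply an $x\times y$ and a $y\times z$ matrix whose entries are integers of logarithmic length. Dimensions are rounded up. By padding and splitting, a constant-factor change in the dimensions changes this time by a constant factor. We use two known bounds.

\begin{lemma}[Coppersmith~\cite{Cop82}; see~\cite{Wil14} for the implementation]\label{lem:cop}
$\MM(N,N^{0.172},N)=\tO(N^2)$.
\end{lemma}

\begin{lemma}[Uzna\'nski~{\cite[Theorem~1.1]{Uzn26}}; see also~\cite{AvdBZ26}]\label{lem:uzn}
If $a,b,c>0$ and $c\le ab/(a+b)$, then $\MM(N^a,N^c,N^b)\le N^{a+b+o(1)}$.
\end{lemma}

Lemma~\ref{lem:uzn} is stated in~\cite{Uzn26} as a bound on the exponent in characteristic zero. It transfers to integer matrices in the standard way: fix a bilinear algorithm over $\mathbb Q$, clear its denominators, and apply it recursively. All intermediate values then have $O(\log N)$ bits.

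\subsection{Problem Definition}

We follow the terminology of~\cite{DMVX24}.

\begin{definition}[$\cl{k,\ell}$]
The input is a graph $G$ together with the list of all its $\ell$-cliques. The task is to output every $k$-clique of $G$.
\end{definition}

We may assume that adjacency in $G$ can be tested in $\tO(1)$ time. For $\ell=1$ we have time to build the adjacency matrix. For $\ell\ge2$ we keep only the $O(\Delta_\ell)$ edges that occur in the list and sort them. Dropping the other edges destroys no clique of size $\ell$ or more.

\subsection{Admissible Parameters}

Our algorithms multiply matrices of only two shapes. The next definition lets us treat the $n^{o(1)}$ and the polylogarithmic bounds together.

\begin{definition}\label{def:adm}
Let $g\ge1$ be an integer, let $\sigma>0$ and $\eta\ge0$ be constants with $\sigma+1/g\le1/2$, and put $\beta=\frac{g+2}{g+1}$. The triple $(g,\sigma,\eta)$ is \emph{admissible} if, for integers $L\ge1$ and with $Q=2^L$ and $N=2^{gL}$,
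\begin{align}
\MM\big(N,\ N^{\sigma}Q,\ NQ\big)&=\tO\big(N^{\eta}\cdot N^2Q\big),\label{eq:A1}\\
\MM\big(N^{1-\sigma},\ N^{\sigma}\beta^L,\ Q\big)&=\tO\big(N^{\eta}\cdot N^{1-\sigma}Q\big).\label{eq:A2}
\end{align}
\end{definition}

In words, both products take time proportional to their output size, up to a factor $\tO(N^\eta)$.

\begin{lemma}\label{lem:adm}
The triple $(3,2/15,\eta)$ is admissible for every $\eta>0$. The triple $(15,1/200,0)$ is admissible.
\end{lemma}

\begin{proof}
Note that $Q=N^{1/g}$ and $\beta^L=Q^{\log\beta}$. The product in~\eqref{eq:A1} splits into $Q$ products of shape $N\times N^{\sigma+1/g}\times N$.

For the first triple, $\sigma+1/g=7/15<1/2$, so~\eqref{eq:A1} follows from Lemma~\ref{lem:uzn} with $a=b=1$. For~\eqref{eq:A2}, apply Lemma~\ref{lem:uzn} with $a=13/15$ and $b=1/3$, so that $ab/(a+b)=13/54$. Since $\log(5/4)=0.3219\ldots<29/90$, the inner exponent is
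\[
c=\frac2{15}+\frac{\log(5/4)}{3}<\frac{36}{270}+\frac{29}{270}=\frac{13}{54}.
\]

For the second triple, $\sigma+1/g<0.072$, so~\eqref{eq:A1} follows from Lemma~\ref{lem:cop}. In~\eqref{eq:A2} the inner dimension is $Q^{0.075+\log(17/16)}\le Q^{0.163}$. Split the $N^{1-\sigma}\ge Q$ rows into blocks of size $Q$ and apply Lemma~\ref{lem:cop} to each block.
\end{proof}

From now on $(g,\sigma,\eta)$ is a fixed admissible triple.

\section{Computing Selected Entries of Many Products}\label{sec:batch}

In this section $Q=2^L$ and $N=2^{gL}$. We identify $[N]$ with $\{0,1\}^{gL}$.

\begin{theorem}\label{thm:select}
Let $M$ and $D$ be positive integers with $MD\le N^\sigma$, and let $W\subseteq[N]^2$. For $i\in[M]$ and $\kappa\in\{0,1\}^L$, let $X_{i,\kappa}\in\mathbb Z^{N\times D}$ and $Y_{i,\kappa}\in\mathbb Z^{D\times N}$ have $O(\log N)$-bit entries. Then the values $(X_{i,\kappa}Y_{i,\kappa})[a,b]$, for all $i$, all $\kappa$ and all $(a,b)\in W$, can be computed deterministically in time
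\[
\tO\Big(N^\eta\big(N^2Q+|W|\cdot MQ\big)\Big).
\]
\end{theorem}

\subsection{The Layout}

For words $h,h'\in[g+1]^L$, let $\agr(h,h')$ be the number of positions in which they agree. We need $M$ words with small agreements. The following is the greedy construction of weak designs~\cite{RRV02}.

\begin{lemma}\label{lem:design}
In $\tO(M^2N)$ time one can find $h_1,\dots,h_M\in[g+1]^L$ such that for every $i\in[M]$,
\[
\sum_{j\ne i}2^{\agr(h_i,h_j)}\le4M\beta^L .
\]
\end{lemma}

\begin{proof}
For a fixed word $h'$ and a uniformly random word $h$, the expectation of $2^{\agr(h,h')}$ is $(1+\frac1{g+1})^L=\beta^L$. We can therefore choose $2M$ words one after another so that
\[
\sum_{j<i}2^{\agr(h_i,h_j)}\le(i-1)\beta^L
\]
for each $i$. Each word is found by trying all $(g+1)^L\le N$ candidates. The sum of $2^{\agr(h_i,h_j)}$ over all ordered pairs $i\ne j$ is then less than $4M^2\beta^L$. Hence fewer than $M$ of the $2M$ indices $i$ violate the claimed inequality. Keep $M$ of the others.
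\end{proof}

A \emph{cell} is a table $r$ of bits with $L$ rows and $g+1$ columns. There are $NQ$ cells. The word $h_i$ selects the entry $r[l,h_i(l)]$ in each row $l\in[L]$. Define
\begin{itemize}
\item $\key_i(r)\in\{0,1\}^L$ to be the string of the selected entries, and
\item $\rest_i(r)\in\{0,1\}^{gL}=[N]$ to be the string of the other entries, in row-major order.
\end{itemize}
For each $i$, the map $r\mapsto(\key_i(r),\rest_i(r))$ is a bijection from the cells to $\{0,1\}^L\times[N]$. Let $\cell_i(\kappa,b)$ be its inverse. This is the cell that receives column $b$ of the product with index $(i,\kappa)$.

For $i\in[M]$ and $b\in[N]$, the cells $\cell_i(\kappa,b)$ also receive columns of other products. The set of indices of these products is
\[
Z_{i,b}=\Big\{\big(j,\ \key_j(\cell_i(\kappa,b))\big)\ :\ j\in[M]\setminus\{i\},\ \kappa\in\{0,1\}^L\Big\}.
\]
The point of the layout is that this set is small.

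\begin{lemma}\label{lem:Z}
We have $|Z_{i,b}|\le4M\beta^L$, and $Z_{i,b}$ can be computed in $\tO(M\beta^L)$ time.
\end{lemma}

\begin{proof}
Fix $j\ne i$ and let $r=\cell_i(\kappa,b)$. The $l$-th bit of $\key_j(r)$ is $r[l,h_j(l)]$. If $h_j(l)=h_i(l)$, this bit is $\kappa_l$. Otherwise $h_i$ does not select this entry, so it is a bit of $b$ and does not depend on $\kappa$. As $\kappa$ varies, $\key_j(r)$ thus takes exactly $2^{\agr(h_i,h_j)}$ values, and we can write them down directly. Now sum over $j$ using Lemma~\ref{lem:design}.
\end{proof}

\subsection{Algorithm}

Let $\mathbf X$ be the $N\times MQD$ matrix obtained by writing all the $X_{j,\kappa}$ side by side. Its columns form blocks of size $D$, indexed by the pairs $(j,\kappa)$.

Let $\mathbf Y$ be the $MQD\times NQ$ matrix whose rows form blocks in the same way and whose columns are indexed by the cells. For each $j\in[M]$, block $(j,\key_j(r))$ of column $r$ contains column $\rest_j(r)$ of $Y_{j,\key_j(r)}$. All other blocks of column $r$ are zero.

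When $Z_{i,b}$ is used as an index set, it stands for the union of its blocks. We write $C_{i,b}=\{\cell_i(\kappa,b):\kappa\in\{0,1\}^L\}$.

\begin{algorithm}[ht]
\caption{Selected entries of $MQ$ products.}\label{alg:select}
\textbf{Input:} The matrices $X_{i,\kappa}$ and $Y_{i,\kappa}$, and the set $W$.\\
\textbf{Output:} $(X_{i,\kappa}Y_{i,\kappa})[a,b]$ for all $i,\kappa$ and all $(a,b)\in W$.
\begin{enumerate}
\item\label{s:setup} Find the words of Lemma~\ref{lem:design}, and build $\mathbf X$ and $\mathbf Y$.
\item\label{s:S} Compute $S=\mathbf X\mathbf Y$.
\item\label{s:split} For each $b\in[N]$, split $\{a:(a,b)\in W\}$ into as few sets $R$ of size at most $\lceil N^{1-\sigma}\rceil$ as possible.
\item\label{s:corr} For each $i\in[M]$, each $b\in[N]$, and each set $R$ formed for $b$:
\begin{enumerate}
\item compute $T=\mathbf X[R,Z_{i,b}]\cdot\mathbf Y[Z_{i,b},C_{i,b}]$;
\item for each $a\in R$ and $\kappa\in\{0,1\}^L$, let $r=\cell_i(\kappa,b)$ and report $S[a,r]-T[a,r]$ as the value of $(X_{i,\kappa}Y_{i,\kappa})[a,b]$.
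\end{enumerate}
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
We analyze Algorithm~\ref{alg:select}.

\paragraph{Correctness.}
Let $r=\cell_i(\kappa,b)$. Column $r$ of $\mathbf Y$ is zero outside the blocks $(j,\key_j(r))$ with $j\in[M]$. For $j=i$ this is the block $(i,\kappa)$. It contains column $b$ of $Y_{i,\kappa}$, and it is not in $Z_{i,b}$. The blocks with $j\ne i$ all lie in $Z_{i,b}$, by the definition of that set. Therefore
\[
S[a,r]=(X_{i,\kappa}Y_{i,\kappa})[a,b]+\mathbf X[a,Z_{i,b}]\cdot\mathbf Y[Z_{i,b},r]
=(X_{i,\kappa}Y_{i,\kappa})[a,b]+T[a,r].
\]

\paragraph{Runtime analysis.}
We have $MQD\le N^\sigma Q\le\sqrt N$. So Step~\ref{s:setup} takes $\tO(N^2Q)$ time, and by~\eqref{eq:A1} Step~\ref{s:S} takes $\tO(N^\eta N^2Q)$ time. Step~\ref{s:split} takes $\tO(N+|W|)$ time and forms at most $N+|W|/N^{1-\sigma}$ sets in total.

By Lemma~\ref{lem:Z}, each product in Step~\ref{s:corr} has inner dimension at most $4MD\beta^L\le4N^\sigma\beta^L$. It has at most $\lceil N^{1-\sigma}\rceil$ rows and exactly $Q$ columns. By~\eqref{eq:A2}, it can be set up and computed in $\tO(N^\eta N^{1-\sigma}Q)$ time. The total cost of Step~\ref{s:corr} is therefore
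\[
\tO\Big(M\cdot\big(N+|W|/N^{1-\sigma}\big)\cdot N^\eta N^{1-\sigma}Q\Big)
=\tO\Big(N^\eta\big(MN^{2-\sigma}Q+|W|\cdot MQ\big)\Big).
\]
Since $M\le N^\sigma$, this is within the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
Use the triple $(3,2/15,\eta)$ with $\eta>0$ arbitrarily small. Pad $N$ to a power of $8$ and set $M=\lfloor N^\sigma/D\rfloor$. Apply Theorem~\ref{thm:select} to batches of $MQ\le N^{7/15}$ pairs, filling the last batch with zero matrices. There are $\Omega(\sqrt N)$ pairs, so the filling costs only a constant factor. The time per pair is $\tO(N^\eta(N^2/M+|W|))$, and $N^2/M\le2N^{2-\sigma}D$.
\end{proof}

\section{Listing Triangles in Unbalanced Graphs}\label{sec:tri}

\begin{theorem}\label{thm:tri}
Let $\sqrt N\le N'\le N^{O(1)}$. Consider a tripartite graph on parts $A,B,C$ with $|A|,|B|\le N$ and $|C|\le N'$, given by its adjacency matrices. A Las Vegas algorithm lists its $t$ triangles in expected time
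\[
\tO\Big(N^\eta\big(N^{2-\sigma}N'+t\big)\Big).
\]
If $\eta>0$, a deterministic algorithm achieves this bound with $2\eta$ in place of $\eta$.
\end{theorem}

Add isolated nodes so that $|A|=|B|=N=2^{gL}$; this changes $N$ by a constant factor. Let $Q=2^L$, let $H$ be the largest power of two with $H\le N^\sigma$, and set $P=HQ$. Then $P\le\sqrt N=O(N')$. We cut $C$ into $O(N'/P)$ chunks of size $P$, padding the last one, and treat the chunks separately. Every triangle belongs to exactly one chunk, and $N^2Q=O(N^{2-\sigma}P)$. So it suffices to handle the case $C=[P]$ in time
\begin{equation}\label{eq:chunk}
\tO\big(N^\eta(N^2Q+t)\big),
\end{equation}
with $2\eta$ in place of $\eta$ for the deterministic algorithm.

\subsection{Algorithm}

A \emph{witness} of an edge $(a,b)\in A\times B$ is a common neighbor of $a$ and $b$ in $C$. Let $t_{ab}$ be the number of witnesses. For a set $F\subseteq C$, let $u_F(a,b)$ be the number of witnesses in $F$, and let $v_F(a,b)$ be their sum as integers in $[P]$. If $u_F(a,b)=1$, then $v_F(a,b)$ is a witness.

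Suppose $|F|\le D$. Then $u_F$ is given by the product of the $A\times F$ and $F\times B$ adjacency matrices, which has shape at most $N\times D\times N$. The same holds for $v_F$ after multiplying row $c$ of the second matrix by $c$, for each $c\in F$. Now let $D\le H$ be a power of two and $M=H/D$, so that $MQ=P/D$. Theorem~\ref{thm:select} computes $u_F$ and $v_F$ on a set $W$ of edges, for any $P/D$ such sets $F$, in time
\begin{equation}\label{eq:call}
\tO\Big(N^\eta\big(N^2Q+|W|\cdot P/D\big)\Big).
\end{equation}

\begin{algorithm}[ht]
\caption{Triangle listing for $|A|=|B|=N$ and $C=[P]$.}\label{alg:tri}
\textbf{Input:} The three adjacency matrices.\\
\textbf{Output:} All triangles.
\begin{enumerate}
\item\label{t:count} Compute $t_{ab}$ for all edges $(a,b)\in A\times B$ with one matrix product. Let $t$ be the sum of these numbers.
\item\label{t:class} For each edge with $t_{ab}\ge1$, let $D$ be the largest power of two with $D\le H$ and $t_{ab}D\le P/2$. If there is none, let $D=1$. Put the edge in the class $W_D$.
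\item Until $t$ distinct triangles have been found, repeat the following \emph{round}. For each power of two $D\le H$:
\begin{enumerate}
\item partition $C$ uniformly at random into $P/D$ buckets of size $D$;
\item compute $u_F(a,b)$ and $v_F(a,b)$ for all buckets $F$ and all $(a,b)\in W_D$, using Algorithm~\ref{alg:select};
\item whenever $u_F(a,b)=1$, insert the triangle $(a,b,v_F(a,b))$ into a balanced search tree.
\end{enumerate}
\item Output the contents of the search tree.
\end{enumerate}
\end{algorithm}

\paragraph{Correctness.}
Every inserted triple is a triangle, and the loop ends only when all $t$ triangles have been found.

\paragraph{Runtime analysis.}
Since $P\le N^\sigma Q$, Step~\ref{t:count} takes $\tO(N^\eta N^2Q)$ time by~\eqref{eq:A1}.

If $D<H$, the choice of $D$ in Step~\ref{t:class} gives $t_{ab}\cdot2D>P/2$, that is, $P/D<4t_{ab}$, for every $(a,b)\in W_D$. For $D=H$ we have $|W_H|\cdot P/H\le N^2Q$. Hence
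\begin{equation}\label{eq:charge}
\sum_D|W_D|\cdot P/D\le N^2Q+4t .
\end{equation}
There are $O(\log N)$ values of $D$. By~\eqref{eq:call} and~\eqref{eq:charge}, one round takes time~\eqref{eq:chunk}.

It remains to bound the number of rounds. Fix a triangle $(a,b,c)$ with $(a,b)\in W_D$. A round finds it if no other witness of $(a,b)$ lies in the bucket of $c$. This is certain if $D=1$. If $D>1$, then $t_{ab}D\le P/2$. Each other witness lies in the bucket of $c$ with probability $(D-1)/(P-1)\le D/P$, so the round fails with probability at most $1/2$. The probability that some triangle is still missing after $s$ rounds is thus at most $N^2P\cdot2^{-s}$, and the expected number of rounds is $O(\log N)$. This proves the first part of Theorem~\ref{thm:tri}.

\subsection{Derandomization}

We replace the random buckets by an explicit expander, as is common in sparse recovery.

\begin{lemma}[Guruswami, Umans and Vadhan~\cite{GUV09}]\label{lem:guv}
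Fix a constant $\eta>0$. For all $\lambda\le P$ there is a bipartite multigraph with left side $[P]$, left degree $d=(\log P)^{O(1)}$ and at most $d^2\lambda^{1+\eta}$ right nodes, in which every set $U$ of at most $\lambda$ left nodes has at least $\frac34d|U|$ neighbors. The neighbors of a left node can be computed in $(\log P)^{O(1)}$ time.
\end{lemma}

Run Steps~\ref{t:count} and~\ref{t:class} as before. Fix $D$ and let $\lambda=P/D$. Every edge in $W_D$ has at most $\lambda$ witnesses.

Take the graph of Lemma~\ref{lem:guv}, and cut the neighborhood of each right node into as few \emph{pieces} of size at most $D$ as possible. There are at most $d^2\lambda^{1+\eta}+dP/D=\tO(\lambda^{1+\eta})$ pieces, and every element of $C$ lies in at most $d$ of them. Moreover, every nonempty $U\subseteq C$ with $|U|\le\lambda$ meets some piece in exactly one element. Indeed, $U$ has $d|U|$ incident edges and more than $d|U|/2$ neighbors, so some right node is adjacent to exactly one element of $U$.

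Compute $u_F$ and $v_F$ on $W_D$ for all pieces $F$. This takes $\tO(\lambda^\eta)\le\tO(N^\eta)$ calls, each of cost~\eqref{eq:call}.

Then process each $(a,b)\in W_D$ as follows. While some piece $F$ has $u_F(a,b)=1$, output the witness $c=v_F(a,b)$. For every piece $F'$ containing $c$, subtract $1$ from $u_{F'}(a,b)$ and $c$ from $v_{F'}(a,b)$. The counters always describe the set of witnesses not yet output. That set has size at most $\lambda$, so the loop continues until it is empty. With a queue of the pieces whose count is $1$, this takes $\tO(\lambda^{1+\eta})$ time per edge.

By~\eqref{eq:charge}, the total time is $\tO(N^{2\eta}(N^2Q+t))$. This completes the proof of Theorem~\ref{thm:tri}.\qed

\section{Optimal Listing Algorithms for Larger Cliques}\label{sec:cliques}

We now prove the following statement, where $e_{k,\ell}=e_{k,\ell}(\sigma)$ is defined in~\eqref{eq:e}.

\begin{theorem}\label{thm:general}
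For all constants $1\le\ell<k$, a Las Vegas algorithm solves $\cl{k,\ell}$ in expected time
\[
\tO\Big(\Delta_\ell^{k\eta}\big(\Delta_\ell^{e_{k,\ell}}+t\big)\Big).
\]
If $\eta>0$, a deterministic algorithm achieves this bound with $2\eta$ in place of $\eta$.
\end{theorem}

The triple $(3,2/15,\eta)$ with $\eta$ arbitrarily small gives Theorems~\ref{thm:main} and~\ref{thm:kl}(a). The triple $(15,1/200,0)$ gives Theorems~\ref{thm:polylog} and~\ref{thm:kl}(b). The reductions below are deterministic, so we only spell out the first bound.

\subsection{Analysis for \texorpdfstring{$\cl{k,1}$}{(k,1)-Clique-Listing}}\label{sec:k1}

For $k=2$ we have $e_{2,1}=2$, and we test all pairs of nodes.

Let $k\ge3$, and put $p=\lfloor2k/5\rfloor\ge1$ and $p'=k-2p$. Then $p'\ge k/5\ge p/2$. Order the nodes of $G$. Let $A$ and $B$ be two copies of the set of $p$-cliques, and let $C$ be the set of $p'$-cliques. For each of the pairs of parts $(A,B)$, $(A,C)$ and $(B,C)$, join $K$ in the first part to $K'$ in the second if $K\cup K'$ is a clique and every node of $K$ precedes every node of $K'$.

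The triangles of this graph are in bijection with the $k$-cliques of $G$: a clique corresponds to its first $p$ nodes, its next $p$ nodes and its last $p'$ nodes.

Set $N=n^p$ and $N'=n^{p'}\ge\sqrt N$. Building the adjacency matrices takes $\tO(N^2+NN')\le\tO(N^{2-\sigma}N')$ time. Since $N^{2-\sigma}N'=n^{k-\sigma p}=n^{e_{k,1}}$, Theorem~\ref{thm:tri} lists the triangles in expected time $\tO(n^{p\eta}(n^{e_{k,1}}+t))$. This proves Theorem~\ref{thm:general} for $\ell=1$.

\subsection{Analysis for \texorpdfstring{$\cl{k,\ell}$ with $\ell\ge2$}{(k,l)-Clique-Listing}}

We use induction on $\ell$. Algorithm~\ref{alg:kl} is the recursion of~\cite{DMVX24}, arranged so that no clique is reported twice. Write $\Delta=\Delta_\ell$, $e=e_{k,1}$ and $e'=e_{k-1,\ell-1}$.

\begin{algorithm}[ht]
\caption{$\cl{k,\ell}$ for $\ell\ge2$.}\label{alg:kl}
\textbf{Input:} A graph $G$ with ordered nodes, and the list of its $\Delta$ $\ell$-cliques.\\
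\textbf{Output:} All $k$-cliques of $G$.
\begin{enumerate}
\item Let $x=\Delta^{(e-1)/(e+e'-1)}$. Call a node \emph{heavy} if it lies in more than $x$ $\ell$-cliques, and \emph{light} otherwise.
\item For each $\ell$-clique $K$ that contains a light node, let $v$ be its first light node, and add $K\setminus\{v\}$ to a list $\mathcal L_v$.
\item\label{k:light} For each $v$ with $\mathcal L_v\ne\emptyset$, let $G_v$ be the subgraph induced by the neighbors of $v$ that are heavy or come after $v$. Solve $\cl{k-1,\ell-1}$ on $G_v$ with the list $\mathcal L_v$, and output each clique found together with $v$.
\item\label{k:heavy} Solve $\cl{k,1}$ on the subgraph induced by the heavy nodes.
\end{enumerate}
\end{algorithm}

\paragraph{Correctness.}
For a light node $v$, the $j$-cliques of $G$ whose first light node is $v$ are exactly the sets $K'\cup\{v\}$ with $K'$ a $(j-1)$-clique of $G_v$. Taking $j=\ell$ shows that $\mathcal L_v$ is the list of all $(\ell-1)$-cliques of $G_v$. Taking $j=k$ shows that Step~\ref{k:light} reports each $k$-clique with a light node exactly once. (If $\mathcal L_v$ is empty, then $G_v$ has no $(k-1)$-clique.) Step~\ref{k:heavy} reports the remaining $k$-cliques.

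The graphs $G_v$ are never built. They are induced subgraphs of $G$, so the recursive calls need only their lists and the adjacency test for $G$.

\paragraph{Runtime analysis.}
The first two steps take $\tO(\Delta)$ time. The outputs of the calls in Steps~\ref{k:light} and~\ref{k:heavy} partition the $k$-cliques, so their sizes sum to $t$. Since $|\mathcal L_v|\le x$ and $\sum_v|\mathcal L_v|\le\Delta$, we have $\sum_v|\mathcal L_v|^{e'}\le\Delta x^{e'-1}$. There are at most $\ell\Delta/x$ heavy nodes. By the induction hypothesis and Section~\ref{sec:k1}, the expected total time is
\[
\tO\Big(\Delta^{k\eta}\big(\Delta x^{e'-1}+(\Delta/x)^{e}+t\big)\Big).
\]
For our choice of $x$, the first two terms both equal $\Delta^{ee'/(e+e'-1)}$. Finally,
\[
1-\frac{e+e'-1}{ee'}=\Big(1-\frac1e\Big)\Big(1-\frac1{e'}\Big)=1-\frac1{e_{k,\ell}}
\]
by~\eqref{eq:e}, so this exponent is $e_{k,\ell}$. This completes the proof of Theorem~\ref{thm:general}.\qed

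\begin{remark}
The same bounds hold if $t$ is part of the input and we must output $\min\{t,\Delta_k\}$ cliques. Pass the number $t'$ of cliques still needed to each recursive call and each chunk. If Step~\ref{t:count} of Algorithm~\ref{alg:tri} counts more than $t'+P$ triangles, delete edges between $A$ and $B$ until the count lies in $[t',t'+P]$. This is possible because each edge lies in at most $P$ triangles.
\end{remark}

\subsection{Comparing the Ranges of \texorpdfstring{$t$}{t}}

\begin{proposition}\label{prop:range}
For all $k\ge21$ and $1\le\ell<k$, we have $e_{k,\ell}(2/15)<\gamma_{k,\ell}$.
\end{proposition}

\begin{proof}
Let $f=k^2-2k-1$. Put $\sigma_j=\frac2{15}\lfloor2j/5\rfloor$ and $\theta_j=\frac{\sigma_j}{(j-1)(j-\sigma_j)}$, so that $1-1/e_{j,1}=(1-1/j)(1-\theta_j)$. With both products taken over $k-\ell<j\le k$,
\begin{align*}
1-\frac1{e_{k,\ell}}&=\frac{k-\ell}{k}\prod_j(1-\theta_j),\\
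1-\frac1{\gamma_{k,\ell}}&=\frac{k-\ell}{k}\cdot\frac{f-\ell}{f}=\frac{k-\ell}{k}\prod_j\Big(1-\frac1{f-k+j}\Big).
\end{align*}
We compare the two products factor by factor.

For $j\ge3$ we have $\sigma_j\ge4(j-2)/75$, which gives
\[
\frac1{\theta_j}=(j-1)\Big(\frac j{\sigma_j}-1\Big)\le\frac{71j+79}{4}+\frac{75}{2(j-2)} .
\]
So $1/\theta_j<f-k+j$ holds as long as
\[
\frac{67j+83}{4}+\frac{75}{2(j-2)}<k^2-3k .
\]
The left side is convex in $j$, so it suffices to check $j=3$ and $j=k$. At $j=3$ it equals $108.5$, and at $j=k$ it is less than $16.75k+23$. For $k\ge21$, both values are less than $18k\le k^2-3k$. This settles the case $\ell\le k-2$.

If $\ell=k-1$, the index $j=2$ also occurs, and we treat it together with $j=3$. These two factors contribute $(1-\theta_2)(1-\theta_3)=1-1/43$ to the first product. They contribute $1-2/(k^2-3k+2)\ge1-1/190$ to the second. So the first product is again the smaller one.
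\end{proof}

\begin{thebibliography}{ALPPW26}
\small

\bibitem[ALPPW26]{ALPPW26} J.~Alman, B.~Li, N.~Pant, K.~Pratt and R.~Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.

\bibitem[AMS12]{AMS12} N.~Alon, A.~Moitra and B.~Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. In \emph{STOC}, 2012.

\bibitem[AV26]{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem[AvdBZ26]{AvdBZ26} A.~Amanov, M.~van den Berg and J.~Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

\bibitem[AYZ97]{AYZ97} N.~Alon, R.~Yuster and U.~Zwick. Finding and counting given length cycles. \emph{Algorithmica}, 17, 1997.

\bibitem[BG26]{BG26} K.~Bringmann and E.~Gorbachev. Separations between submodular-like graph widths. arXiv:2611.17307, 2026.

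\bibitem[BPVZ14]{BPVZ14} A.~Bj\"orklund, R.~Pagh, V.~Vassilevska Williams and U.~Zwick. Listing triangles. In \emph{ICALP}, 2014.

\bibitem[CIMY26]{CIMY26} T.~M.~Chan, R.~Itakura, Z.~Ma and Y.~Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.

\bibitem[CN85]{CN85} N.~Chiba and T.~Nishizeki. Arboricity and subgraph listing algorithms. \emph{SIAM J. Comput.}, 14(1), 1985.

\bibitem[Cop82]{Cop82} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 11(3), 1982.

\bibitem[DMVX24]{DMVX24} M.~Dalirrooyfard, S.~Mathialagan, V.~Vassilevska Williams and Y.~Xu. Towards optimal output-sensitive clique listing or: Listing cliques from smaller cliques. In \emph{STOC}, 2024. arXiv:2307.15871.

\bibitem[GKL09]{GKL09} L.~Gasieniec, M.~Kowaluk and A.~Lingas. Faster multi-witnesses for Boolean matrix multiplication. \emph{Inf. Process. Lett.}, 109(4), 2009.

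\bibitem[GUV09]{GUV09} V.~Guruswami, C.~Umans and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56(4), 2009.

\bibitem[KL26]{KL26} S.~R.~Karingula and S.~Lovett. A simplified proof of polynomial improvements for 3SUM and APSP. arXiv:2610.15663, 2026.

\bibitem[KPP16]{KPP16} T.~Kopelowitz, S.~Pettie and E.~Porat. Higher lower bounds from the 3SUM conjecture. In \emph{SODA}, 2016.

\bibitem[Maj26]{Maj26} R.~Majdoddin. Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems. arXiv:2610.17420, 2026.

\bibitem[MN14]{MN14} M.~A.~Maddah-Ali and U.~Niesen. Fundamental limits of caching. \emph{IEEE Trans. Inf. Theory}, 60(5), 2014.

\bibitem[NP85]{NP85} J.~Ne\v{s}et\v{r}il and S.~Poljak. On the complexity of the subgraph problem. \emph{Comment. Math. Univ. Carolin.}, 26(2), 1985.

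\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. Syst. Sci.}, 49(2), 1994.

\bibitem[Ope26]{Ope26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[P\u{a}t10]{Pat10} M.~P\u{a}tra\c{s}cu. Towards polynomial lower bounds for dynamic problems. In \emph{STOC}, 2010.

\bibitem[RRV02]{RRV02} R.~Raz, O.~Reingold and S.~Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. Syst. Sci.}, 65(1), 2002.

\bibitem[STD17]{STD17} K.~Shanmugam, A.~M.~Tulino and A.~G.~Dimakis. Coded caching with linear subpacketization is possible using Ruzsa--Szemer\'edi graphs. In \emph{ISIT}, 2017.

\bibitem[Uzn26]{Uzn26} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\bibitem[VX20]{VX20} V.~Vassilevska Williams and Y.~Xu. Monochromatic triangles, triangle listing and APSP. In \emph{FOCS}, 2020.

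\bibitem[Wil14]{Wil14} R.~Williams. New algorithms and lower bounds for circuits with linear threshold gates. In \emph{STOC}, 2014.

\end{thebibliography}

\end{document}
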